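\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\dD}{\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bp}{\boldsymbol\pi}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\fj}{\mathfrak j}
\newcommand{\sn}{\mathsf n}
\newcommand{\ini}{{\rm in}}
\newcommand{\op}{{\rm op}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}[section]
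\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[On the semiclassical limit of the Dirac--Maxwell system]{On the semiclassical limit of the Dirac--Maxwell system: convergence to the relativistic Vlasov--Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the three-dimensional relativistic Vlasov--Maxwell system as the semiclassical limit of the Dirac--Maxwell system for mixed states. The charges are not smeared, and the data may be large and need not be polarized on the energy bands. The quantum solutions exist and converge for as long as the limiting field stays bounded, in particular on the whole lifespan of a classical solution. For smooth polarized data the error is of order $\hbar$, which is optimal. The proof uses a gauge-invariant form of Weyl's variables, in which we propagate regularity and prove a smoothing estimate for the field, both uniformly in $\hbar$.
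\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:1}

A collisionless plasma of fast particles is described by the relativistic Vlasov--Maxwell system. The corresponding quantum mean-field model is the Dirac--Maxwell system, and the first model should follow from the second when the Planck constant $\hbar\in(0,1]$ tends to zero. We take the mass, the charge and the speed of light equal to one. In the temporal gauge, the quantum system reads
\begin{equation}
\label{DM}
\left\{
\begin{array}{l}
i\hbar\,\partial_t\hat\rho=[H,\hat\rho],\qquad H:=\alpha\cdot\bp+\beta,\qquad \bp:=-i\hbar\nabla-A,\\[0.6em]
\partial_tE-\curl B=-J,\qquad \partial_tB+\curl E=0,\qquad \partial_tA=-E,\\[0.6em]
\Div E=\sn,\qquad B=\curl A.
\end{array}\right.
\end{equation}
Here $\alpha_1,\alpha_2,\alpha_3$ and $\beta=\mathrm{diag}(I_2,-I_2)$ are the Dirac matrices: they are Hermitian, anticommute, and have square $I_4$. The operator $\hat\rho$ is self-adjoint and trace class on $L^2(\R^3;\C^4)$. Its kernel $\rho(X,Y)\in M_4(\C)$ defines the charge and the current,
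$$
\sn(x):=\tr\rho(x,x),\qquad J(x):=\tr\big(\alpha\,\rho(x,x)\big).
$$
We write $F:=(E,B)\in\R^6$, we denote anticommutators by $\{\cdot,\cdot\}$, and we sum over repeated vector indices.

It is convenient to represent the state by a sequence of orbitals $\Psi=(\psi_j)_{j\ge1}$,
\begin{equation}
\label{orb}
\hat\rho=\sum_{j\geq1}\varepsilon_j\,|\psi_j\rangle\langle\psi_j|,\qquad \varepsilon_j\in\{-1,1\},\qquad i\hbar\,\partial_t\Psi=H\Psi .
\end{equation}
Density operators correspond to $\varepsilon_j=1$, and negative signs allow for holes. For fixed $\hbar$, the unknown $(\Psi,A-A_\ini,F)$ solves a semilinear symmetric hyperbolic system with quadratic nonlinearity. Suppose that $A_\ini$ is bounded with all its derivatives and that $\Psi_\ini$, $F_\ini$ belong to every $H^m$. Picard's iteration and the usual product estimate then give a unique maximal solution, continuous in every $H^m$, which can be continued as long as $\Psi$ and $A$ stay bounded. The constraints in the last line of \eqref{DM} are propagated. This is what we call the solution of \eqref{DM}. The existence time given by this argument tends to zero with $\hbar$, and the conserved energy is of no help because it has no sign.

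For the Schr\"odinger--Poisson system, the semiclassical limit of mixed states was obtained by P.-L.~Lions and T.~Paul \cite{LP} and by P.~Markowich and N.~Mauser \cite{MM}. We refer to \cite{Laf,LafSaf} for quantitative versions. For the Dirac equation in a \emph{given} field, the limit goes back to \cite{GMMP,Spohn}. It was extended to time-dependent potentials of limited regularity by F.~Golse, N.~Leopold, N.~Mauser, J.~M\"oller and C.~Saffirio \cite{GLMMS}, and convergence rates are studied in \cite{GM1}. The derivation of the relativistic Vlasov--Maxwell system from the coupled system \eqref{DM} is stated as an open problem in \cite[Section 1]{GLMMS}.

The known results with a self-consistent Maxwell field concern other regimes. C.~Sparber and P.~Markowich \cite{SM} construct WKB solutions of the Dirac--Maxwell system with amplitude $O(\sqrt\hbar)$, whose charge vanishes in the limit. N.~Mauser and S.~Selberg \cite{MS} let the speed of light tend to infinity together with $1/\hbar$ and obtain the Vlasov--Poisson system. N.~Leopold and C.~Saffirio \cite{LeoSaf} derive a regularized nonrelativistic Vlasov--Maxwell system from the Maxwell--Schr\"odinger equations with extended charges. Monokinetic limits, which lead to Euler--Maxwell systems, are proved in \cite{Salvi} for the Klein--Gordon--Maxwell system and in \cite{BP} for the Maxwell--Schr\"odinger system.

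In this paper we prove the limit for \eqref{DM} itself. The starting point is an idea of F.~Filbet and F.~Golse \cite{FG1,FG2}, developed for the numerical analysis of the linear von Neumann equation. In Weyl's variables the force acts by multiplication and is no longer singular in $\hbar$. Weighted norms can then be propagated uniformly, and error estimates follow from stability and consistency. For \eqref{DM} one stiff term survives the change of variables, and we only propagate derivatives of the form $\hbar\partial_x$. These give no uniform bound on $\|F\|_{L^\infty}$. Our main new estimate shows that the field is nevertheless H\"older continuous, uniformly in $\hbar$. It combines the local form of the force with the fact that neither the motion inside a band nor the oscillation between the bands resonates with light waves.

In the classical setting, this absence of resonance underlies the theorem of R.~Glassey and W.~Strauss \cite{GS}. It was formulated as a division lemma and as a smoothing effect by F.~Bouchut, F.~Golse and C.~Pallard \cite{BGP1,BGP2}. Our Lemma \ref{lem:div} is a quantum version of their argument, written as a normal form in the sense of \cite{Shatah}. A different mechanism, velocity averaging, is studied for Wigner equations in \cite{GM2}. The use of weighted operator norms to bound spatial densities is borrowed from \cite{Laf}.

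The rest of this section introduces Weyl's variables and states the general convergence result (Theorem \ref{th:1}). Section \ref{sec:2} states what follows when the limit is a classical solution (Theorems \ref{th:2} and \ref{th:3}). Section \ref{sec:3} contains the uniform estimates and the proof of Theorem \ref{th:1}, and Section \ref{sec:4} contains the two other proofs. In Section \ref{sec:5} we construct initial data and show that the rate is optimal.

\subsection{Dirac dynamics in Weyl's variables}
\label{sec:1.1}

As in \cite{FG2} we put $X=x+\hbar y/2$ and $Y=x-\hbar y/2$. We also remove the circulation of $A$ along the segment $[Y,X]$, and define $R$ and $W$ by
\begin{equation}
\label{def:R}
R(x,y):=\exp\Big(-i\,y\cdot\int_{-1/2}^{1/2}A(x+s\hbar y)\,\dD s\Big)\,\rho(X,Y)=\int_{\R^3}W(x,p)\,e^{iy\cdot p}\,\dD p .
\end{equation}
Thus $W$ is the gauge-invariant Wigner matrix of $\hat\rho$, and $p$ is the kinetic momentum. This phase factor, and the equation for $W$ which results from it, are well known in physics \cite{VGE,BGR}; see also \cite{MP}. We use the same symbol for an operator acting on $R$ and for the corresponding operator acting on $W$.

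Let $D:=-i\nabla$, $h(p):=\alpha\cdot p+\beta$, and let $K:=E+\alpha\times B$ be the matrix-valued Lorentz force. We set
\begin{align}
\label{def:P}
\cP^\pm&:=D_y\pm\frac\hbar2D_x\pm\hbar\,y\times B^\pm,\qquad B^\pm(x,y):=\int_{-1/2}^{1/2}\big(\tfrac12\pm s\big)B(x+s\hbar y)\,\dD s,\\
\label{def:Q}
\cQ^\hbar_FR&:=i\,y_j\int_{-1/2}^{1/2}\Big(\big(\tfrac12+s\big)K_j(x+s\hbar y)\,R+\big(\tfrac12-s\big)R\,K_j(x+s\hbar y)\Big)\,\dD s,\\
\label{def:G}
\cG R&:=\partial_tR+\frac12\{\alpha_j,\partial_{x_j}R\}+\frac i\hbar\,[h(D_y),R]-\cQ^\hbar_FR,
\end{align}
where $[h(D_y),R]=[\alpha_j,D_{y_j}R]+[\beta,R]$.

\begin{proposition}
\label{prop:weyl}
Let $A$ be smooth, $E=-\partial_tA$ and $B=\curl A$. Let $\hat\rho(t)$ be any operator with a smooth, rapidly decreasing kernel, and define $R$ by \eqref{def:R}. Then $\|\hat\rho\|_\HS=\hbar^{3/2}\|R\|_{L^2}$, and \eqref{def:R} maps the operators
$$
\bp\hat\rho,\qquad\hat\rho\,\bp,\qquad\partial_t\hat\rho+\frac i\hbar[H,\hat\rho]
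$$
to $\cP^+R$, $\cP^-R$ and $\cG R$ respectively. Moreover
\begin{equation}
\label{stab}
\|R(t)\|_{L^2}\le\|R(0)\|_{L^2}+\int_0^t\|\cG R(s)\|_{L^2}\,\dD s .
\end{equation}
\end{proposition}

\begin{proof}
The first identity follows from $\dD X\dD Y=\hbar^3\dD x\,\dD y$. We have $\rho=e^{i\theta/\hbar}R$, where
$$
\theta(X,Y):=(X-Y)\cdot\int_0^1A(Y+\tau(X-Y))\,\dD\tau=-\theta(Y,X).
$$
Writing $A(X)=\int_0^1\partial_\tau\big(\tau A(Y+\tau(X-Y))\big)\dD\tau$, and then exchanging $X$ and $Y$, we find
$$
\nabla_X\theta-A(X)=\hbar\,y\times B^+,\qquad-\nabla_Y\theta-A(Y)=-\hbar\,y\times B^- .
$$
The kernels of $\bp\hat\rho$ and $\hat\rho\,\bp$ are $(-i\hbar\nabla_X-A(X))\rho$ and $(i\hbar\nabla_Y-A(Y))\rho$. Since $-i\hbar\nabla_X=D_y+\frac\hbar2D_x$ and $i\hbar\nabla_Y=D_y-\frac\hbar2D_x$, they correspond to $\cP^\pm R$. Together with $\partial_t\theta=-\hbar\,y\cdot\int_{-1/2}^{1/2}E(x+s\hbar y)\,\dD s$, this gives \eqref{def:G}. Finally $\cG-\partial_t$ is skew-symmetric in $L^2$, whence \eqref{stab}.
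\end{proof}

Hence the first equation of \eqref{DM} is $\cG R=0$, and $\sn$, $J$ are traces of $R(x,0)$ and $\alpha R(x,0)$. We also record that $[\bp_j,\bp_k]=i\hbar\,\epsilon_{jkl}B_l$, so that
\begin{equation}
\label{comm}
\Big[\partial_t+\frac i\hbar H,\ \bp_j\Big]=K_j,\qquad[\cG,\cP_j^+]\,R=K_j\big(x+\tfrac\hbar2y\big)\,R .
\end{equation}

\subsection{Semiclassical limit}
\label{sec:1.2}

Let $\jb p:=(1+|p|^2)^{1/2}$ and $v(p):=p/\jb p$. The matrix $h(p)$ has eigenvalues $\pm\jb p$, with eigenprojections $\Pi_\pm(p):=\frac12\big(I_4\pm h(p)/\jb p\big)$. We mark solutions of \eqref{DM} with a superscript $\hbar$ and define the densities of the two bands by
$$
f_\pm^\hbar:=\tr\big(\Pi_\pm W^\hbar\big).
$$
The expected limit is the relativistic Vlasov--Maxwell system
\begin{equation}
\label{VM}
\left\{
\begin{array}{l}
\partial_tf_\pm\pm v\cdot\nabla_xf_\pm+(E\pm v\times B)\cdot\nabla_pf_\pm=0,\\[0.6em]
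\displaystyle\partial_tE-\curl B=-\int_{\R^3}v\,(f_+-f_-)\,\dD p,\qquad\partial_tB+\curl E=0,\\[0.9em]
\displaystyle\Div E=\int_{\R^3}(f_++f_-)\,\dD p,\qquad\Div B=0 .
\end{array}\right.
\end{equation}
For $f_-=0$ this is the system for one species. In terms of $f_+(x,p)$ and $-f_-(x,-p)$, it is the usual system for two species of opposite charges. A \emph{weak solution} on $[0,T_*)$ will be a solution in the sense of distributions such that, for every $T<T_*$,
$$
f_\pm\in C([0,T];L^2\text{-weak}),\quad\jb p^2f_\pm\in L^\infty(0,T;L^2),\quad F\in C([0,T];L^2\cap L^\infty)\cap L^\infty(0,T;H^1).
$$

We view $\Psi$ both as a function with values in $\ell^2(\C^4)$ and as the operator $c\mapsto\sum_jc_j\psi_j$ from $\ell^2$ to $L^2$. Its Hilbert--Schmidt norm is $\|\Psi\|_{L^2}$, and its operator norm is denoted by $\|\Psi\|_\op$. The symbol $\bp^m$ stands for the tensor of all products $\bp_{j_1}\cdots\bp_{j_m}$.

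Consider a family of data $(\Psi_\ini^\hbar,A^\hbar_\ini,F_\ini^\hbar)_{0<\hbar\le1}$ satisfying the constraints in \eqref{DM}, where each $A_\ini^\hbar$ is bounded with all its derivatives. We call it \emph{admissible} if $(F_\ini^\hbar)$ is relatively compact in $L^2$ and if, with constants independent of $\hbar$,
\begin{align}
\label{H1}
&\|\jb x^m\Psi_\ini^\hbar\|_{L^2}+\|\bp^m\Psi_\ini^\hbar\|_{L^2}+\|(\hbar\nabla)^mF_\ini^\hbar\|_{L^2}\le C_m\quad\text{for all }m\ge0,\\
\label{H2}
&\|\bp^m\Psi_\ini^\hbar\|_\op\le C\,\hbar^{3/2}\quad\text{for }m=0,1,2,\\
\label{H3}
&\|F_\ini^\hbar\|_{H^2}+\|\jb y^{-3}\,\nabla_xR_\ini^\hbar\|_{L^2}\le C .
\end{align}

\begin{theorem}
\label{th:1}
Consider an admissible family of data. There exists $T_0>0$ such that the solution of \eqref{DM} exists on $[0,T_0]$ for all $\hbar\in(0,1]$. Moreover, every sequence $\hbar\to0$ has a subsequence for which there are $T_*\in[T_0,\infty]$ and a weak solution $(f_\pm,F)$ of \eqref{VM} on $[0,T_*)$ with the following properties.
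\begin{itemize}
\item[$(i)$] For each $T<T_*$, the solution of \eqref{DM} exists on $[0,T]$ for all small $\hbar$ in the subsequence, and
\begin{equation}
\label{conv}
F^\hbar\to F\ \text{ in }C([0,T];L^2\cap L^\infty),\qquad f_\pm^\hbar\to f_\pm\ \text{ in }C([0,T];L^2\text{-weak}).
\end{equation}
\item[$(ii)$] If $T_*<\infty$, then $\sup_{t<T_*}\|F(t)\|_{L^\infty}=\infty$.
\end{itemize}
\end{theorem}

The assumptions have a simple meaning. Condition \eqref{H1} bounds the moments in position and momentum. Condition \eqref{H2} is the Pauli bound for a state made of about $\hbar^{-3}$ orbitals, with a weight; its classical analogue is $\jb p^4f\in L^\infty$. Because of the factor $\jb y^{-3}$, condition \eqref{H3} only requires one $x$-derivative of the \emph{momentum averages} of $W^\hbar_\ini$. There is no smallness condition and no regularity in $p$. Nor do we assume that the interband part $\Pi_+W^\hbar_\ini\Pi_-$ is small, although it oscillates in time with frequency of order $1/\hbar$. By $(ii)$, the convergence can only stop at a singularity of the limiting field.

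\section{Approximation by classical solutions}
\label{sec:2}

We now consider the case where \eqref{VM} has a regular solution. As in \cite[Theorem 1.2]{FG2} and \cite{LafSaf}, the additional regularity is required of the limit only.

\subsection{Convergence on the classical lifespan}
\label{sec:2.1}

By a \emph{classical solution} of \eqref{VM} on $[0,T]$ we mean a $C^1$ solution such that $f_\pm$ have compact support in $[0,T]\times\R^6$, and $F$ is bounded and belongs to $C([0,T];L^2)$.

\begin{theorem}
\label{th:2}
Let $(f_\pm,F)$ be a classical solution of \eqref{VM} on $[0,T]$. Consider an admissible family of data such that $F_\ini^\hbar\to F(0)$ in $L^2$ and $f^\hbar_\pm(0)\to f_\pm(0)$ in the sense of distributions. Then there is $\hbar_0>0$ such that the solution of \eqref{DM} exists on $[0,T]$ for all $\hbar\le\hbar_0$, and \eqref{conv} holds for the whole family.
\end{theorem}

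In the physical case $f_+\ge0\ge f_-$, classical solutions persist as long as their momentum support is bounded \cite{GS}. The recent preprint \cite{OAI} announces that, for one species, they are global for all smooth admissible data. Granting that result, which is not used in this paper, $T$ is arbitrary for such data.

\subsection{Error estimate for the Wigner matrix}
\label{sec:2.2}

We next approximate the whole matrix $W^\hbar$, which also carries the spin. Let $\cQ^0_F$ be given by \eqref{def:Q} with $\hbar=0$. Since multiplication by $y$ corresponds to $i\nabla_p$, the non-stiff part of $\cG$ formally tends to
\begin{equation}
\label{def:V}
\cV_FW:=\partial_tW+\frac12\{\alpha_j,\partial_{x_j}W\}-\cQ^0_FW=\partial_tW+\frac12\{\alpha_j,\partial_{x_j}W\}+\frac12\,\partial_{p_j}\{K_j,W\}.
\end{equation}
The limit problem for the Wigner matrix, known from the linear theory \cite{GMMP,Spohn,GLMMS}, is
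\begin{equation}
\label{spin}
[h,W]=0,\qquad\Pi_\pm\,(\cV_FW)\,\Pi_\pm=0,\qquad W(0)=W_\ini .
\end{equation}
We measure errors in the norm
$$
\cE_t(S):=\sum_{m=0}^2\|(\cP^+)^mS\|_{L^2(\R^6)},
$$
where $\cP^+$ is built with $B^\hbar(t)$. It is a gauge-invariant version of the $L^2$ norm with weight $\jb p^2$.

\begin{theorem}
\label{th:3}
In the setting of Theorem \ref{th:2}, assume that $F\in C^\infty([0,T];H^m)$ for all $m$. Let $W_\ini\in C_c^\infty(\R^6;M_4(\C))$ satisfy $[h,W_\ini]=0$ and $\tr(\Pi_\pm W_\ini)=f_\pm(0)$. Then \eqref{spin} has a unique smooth compactly supported solution $W$ on $[0,T]$. Put $R:=\int We^{iy\cdot p}\,\dD p$. There is a constant $C$ such that, for all $\hbar\le\hbar_0$ and $t\in[0,T]$,
$$
\cE_t\big(R^\hbar(t)-R(t)\big)+\|F^\hbar(t)-F(t)\|_{L^2}\le C\,\Big(\cE_0\big(R^\hbar_\ini-R(0)\big)+\|F_\ini^\hbar-F(0)\|_{L^2}+\hbar\Big).
$$
\end{theorem}

We show in Section \ref{sec:5} that for every Hermitian $W_\ini$ as above there are admissible data for which the right-hand side is $O(\hbar)$, and that this order cannot be improved in general.

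\subsection{Preliminary results}
\label{sec:2.3}

The first lemma contains two classical inequalities. What matters is that their constants depend neither on $A$ nor on $\hbar$. The proof of the second follows R.~Hamilton \cite[Section 12]{Ham}.

\begin{lemma}
\label{lem:mag}
Let $A$ be bounded with all its derivatives, and let $u\in\bigcap_mH^m(\R^3)$ take values in a Hilbert space. Then, for $0\le j\le m$ and $m\geq1$,
\begin{align}
\label{sob}
\|u\|_{L^\infty}&\le C\,\hbar^{-3/2}\sum_{n=0}^2\|\bp^nu\|_{L^2},\\
\label{GN}
\|\bp^ju\|_{L^{2m/j}}&\le C_m\,\|u\|_{L^\infty}^{1-j/m}\,\|\bp^mu\|_{L^2}^{j/m}.
\end{align}
\end{lemma}

\begin{proof}
By scaling we may take $\hbar=1$. The diamagnetic inequality $|\nabla|u||\le|\bp u|$, applied to $u$ and to $\bp u$, and Sobolev's inequality give $\|u\|_{L^6}\le C\|\bp u\|_{L^2}$ and $\|\nabla|u|\|_{L^6}\le\|\bp u\|_{L^6}\le C\|\bp^2u\|_{L^2}$. Since $W^{1,6}\subset L^\infty$, this proves \eqref{sob}.

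Let $a_j$ be the left-hand side of \eqref{GN}. For $0<j<m$ and $q=2m/j$, an integration by parts, the diamagnetic inequality and H\"older's inequality give
$$
a_j^q\le C\int|\bp^{j-1}u|\,|\bp^ju|^{q-2}\,|\bp^{j+1}u|\,\dD x\le C\,a_{j-1}\,a_j^{q-2}\,a_{j+1}.
$$
Thus $a_j^2\le Ca_{j-1}a_{j+1}$. The sequence $C^{j^2/2}a_j$ is therefore log-convex, which yields \eqref{GN}.
\end{proof}

The second lemma is the algebraic link between \eqref{def:V} and \eqref{VM}; compare \cite[Theorem 2]{GLMMS}.

\begin{lemma}
\label{lem:alg}
Let $F$ be bounded, let $W\in L^1_{\rm loc}$ satisfy $[h,W]=0$, and put $f_\pm=\tr(\Pi_\pm W)$. Then $\tr W=f_++f_-$, $\tr(\alpha W)=v\,(f_+-f_-)$ and
$$
\tr\big(\Pi_\pm\cV_FW\big)=\partial_tf_\pm\pm v\cdot\nabla_xf_\pm+\Div_p\big((E\pm v\times B)f_\pm\big).
$$
\end{lemma}

\begin{proof}
From $\{\alpha_j,h\}=2p_j$ we get $\{\alpha_j,\Pi_\pm\}=\alpha_j\pm v_j$ and $\Pi_\pm\alpha_j\Pi_\pm=\pm v_j\Pi_\pm$. Since $W=\Pi_+W\Pi_++\Pi_-W\Pi_-$, the first two identities follow, as well as
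$$
\tfrac12\tr\big(\{\alpha_j,\Pi_\pm\}W\big)=\pm v_jf_\pm .
$$
This gives the transport term. The force term is $\tr(Z_j\partial_{p_j}W)$, where
$$
Z:=\tfrac12\{K,\Pi_\pm\}=E\,\Pi_\pm+\tfrac12(\alpha\pm v)\times B,\qquad\tr(ZW)=(E\pm v\times B)f_\pm .
$$
As $v$ is a gradient, $\Div_pZ=E\cdot\nabla_p\Pi_\pm$. The derivative of a projection has no diagonal blocks, so $\tr\big((\Div_pZ)W\big)=0$ and the force term equals $\Div_p\tr(ZW)$.
\end{proof}

\section{Analysis of the Dirac--Maxwell system}
\label{sec:3}

We fix an admissible family of data and omit the superscript $\hbar$ until Section \ref{sec:3.4}. For an integer $r\ge2$, to be chosen in Proposition \ref{prop:smooth}, we set
$$
\|F\|_*:=\sum_{n=0}^r\|(\hbar\nabla)^nF\|_{L^\infty},\qquad\cN_r(R):=\sum_{|\gamma|+|\gamma'|\le r}\|(\hbar\partial_x)^\gamma\partial_y^{\gamma'}R\|_{L^2}.
$$
Let $\widehat W(k,p)$ be the Fourier transform of $W$ in $x$. By Plancherel's theorem, uniformly in $\hbar$,
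\begin{equation}
\label{def:w}
\cN_r(R)\simeq\|w^r\,\widehat W\|_{L^2},\qquad w(k,p):=1+|p|+\hbar|k| .
\end{equation}
In Sections \ref{sec:3.1}--\ref{sec:3.3} we assume that the solution exists on $[0,T]$ and that
\begin{equation}
\label{boot}
\|F(t)\|_*\le M,\qquad0\le t\le T .
\end{equation}
The constants $C$ and $C_m$ may depend on $r$, on $M$, on an upper bound for $T$ and on the constants in \eqref{H1}--\eqref{H3}. They never depend on $\hbar$.

\subsection{Propagation of regularity}
\label{sec:3.1}

The following result plays the role of \cite[Proposition 4.1]{FG2}. Its proof is given in Appendix \ref{appA}.

\begin{proposition}
\label{prop:reg}
Under \eqref{boot} we have on $[0,T]$, for every $m\geq0$,
\begin{align}
\label{reg1}
&\|\Psi\|_{L^\infty}+\|R\|_{L^\infty(\R^6)}\le C,\\
\label{reg2}
&\|\jb x^m\Psi\|_{L^2}+\|\bp^m\Psi\|_{L^2}+\|(\hbar\nabla)^mF\|_{L^2}\le C_m,\\
\label{reg3}
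&\cN_r(R)\le C .
\end{align}
\end{proposition}

In particular $R(t)$ is a Schwartz function for fixed $\hbar$, which justifies the computations below. Sobolev's inequality and \eqref{reg2} only give $\|F\|_{L^\infty}\le C\hbar^{-3/2}$. To recover \eqref{boot} we must therefore gain more than $3/2$ derivatives.

\subsection{A division lemma}
\label{sec:3.2}

Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices, and let $\Phi:=\sigma\cdot(E+iB)$ be the Riemann--Silberstein form of the field. Then $|\Phi|^2=2|F|^2$, and Maxwell's equations, constraints included, become
\begin{equation}
\label{RS}
\cM\Phi=\sn-\sigma\cdot J,\qquad\cM:=\partial_t+\sigma\cdot\nabla_x .
\end{equation}
The propagator of $\cM$ is a unitary Fourier multiplier, and $\sigma\cdot k$ has only the eigenvalues $\pm|k|$.

A \emph{symbol} is a smooth function $a(k,p)$, defined for $k\ne0$, whose values are scalars or linear maps $M_4(\C)\to M_2(\C)$. It may depend on $\hbar$ and on other parameters. We write $a\in\cS^j$ if for all multi-indices $\gamma,\gamma'$ there are $C$ and $\kappa$, independent of these parameters, such that
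\begin{equation}
\label{def:S}
|\partial_k^\gamma\partial_p^{\gamma'}a|\le C\,|k|^{-j-|\gamma|}\,w^{\kappa}.
\end{equation}
The classes $\cS^j$ are stable under $\partial_p$, and $\cS^j\cS^{j'}\subset\cS^{j+j'}$. If $S(x,y)=\int Z(x,p)e^{iy\cdot p}\dD p$, we define the average $a[S]$, a function of $x$, by
$$
\widehat{a[S]}(k):=\int_{\R^3}a(k,p)\,\widehat Z(k,p)\,\dD p .
$$
An integration by parts gives
\begin{equation}
\label{ibp}
a[y_jS]=-i\,(\partial_{p_j}a)[S].
\end{equation}
The source in \eqref{RS} is $\fj[R]$, where $\fj\in\cS^0$ is the constant symbol $\fj Z:=\tr(Z)\,I_2-\tr(\alpha_jZ)\,\sigma_j$.

\begin{lemma}
\label{lem:div}
For each $a\in\cS^j$ there is a symbol $a^\sharp\in\cS^{j+1}$, supported in the support of $a$, such that every solution of $\cG R=0$ satisfies
\begin{equation}
\label{div}
\cM\big(a^\sharp[R]\big)=a[R]+a^\sharp[\cQ_F^\hbar R].
\end{equation}
The exponents in \eqref{def:S} for $a^\sharp$ depend only on those for $a$.
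\end{lemma}

\begin{proof}
Put $p^\pm:=p\pm\hbar k/2$. In the variables $(k,p)$ we have $\cG=\partial_t+i\cL-\cQ_F^\hbar$, with
$$
\cL Z:=\frac{h(p^+)Z-Zh(p^-)}\hbar .
$$
Hence \eqref{div} holds, at each frequency $k\neq0$, as soon as $i(\sigma\cdot k)\,a^\sharp-i\,a^\sharp\cL=a$. For signs $\mu,\nu$, the map $\cL$ acts on $\Pi_\mu(p^+)Z\,\Pi_\nu(p^-)$ as multiplication by
$$
\omega_{\mu\nu}:=\frac{\mu\jb{p^+}-\nu\jb{p^-}}\hbar .
$$
We may therefore take
$$
a^\sharp Z:=\sum_{\eta,\mu,\nu=\pm}\frac1{i\,(\eta|k|-\omega_{\mu\nu})}\;\frac12\Big(I_2+\eta\,\frac{\sigma\cdot k}{|k|}\Big)\;a\big(\Pi_\mu(p^+)Z\,\Pi_\nu(p^-)\big).
$$

To estimate this symbol we use the inequality $\hbar\le w/|k|$. It shows that the constant $\hbar$ belongs to $\cS^1$. It also shows that $\Pi_\pm$, $v$ and $\jb\cdot$, evaluated at $p+s\hbar k$, satisfy \eqref{def:S} with $j=0$, uniformly for $|s|\le\frac12$. It remains to check that $(\eta|k|-\omega_{\mu\nu})^{-1}\in\cS^1$. Note that if $g\in\cS^0$ is scalar and $|g|\ge\frac12w^{-2}$, then $1/g\in\cS^0$.

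If $\mu=\nu$, then $\eta|k|-\omega_{\mu\nu}=|k|\,g$, with
$$
g=\eta-\mu\,\frac k{|k|}\cdot\int_{-1/2}^{1/2}v(p+s\hbar k)\,\dD s\in\cS^0 .
$$
Since $1-|v(q)|\ge\frac12\jb q^{-2}$ and $\jb{p+s\hbar k}\le w$, we have $|g|\ge\frac12w^{-2}$.

If $\mu=-\nu$, then $\eta|k|-\omega_{\mu\nu}=g/\hbar$, with $g=\eta\hbar|k|-\mu(\jb{p^+}+\jb{p^-})\in\cS^0$. Since $\hbar|k|\le|p^+|+|p^-|$, we have
$$
|g|\ge\big(\jb{p^+}-|p^+|\big)+\big(\jb{p^-}-|p^-|\big)\ge w^{-1},
$$
and $\hbar/g\in\cS^1$.
\end{proof}

The first case expresses that particles are slower than light, and the second that a single photon cannot create a pair.

We next estimate averages that are localized in $k$ and $p$. This is where the local form of the force in Weyl's variables is used. We rewrite \eqref{def:Q} as
$$
\cQ_F^\hbar R=\sum_{l=1}^6\sum_{n=1}^3y_n\int_{-1/2}^{1/2}F_l(x+s\hbar y)\,\Gamma_{nl}(s)R\,\dD s,
$$
where the linear maps $\Gamma_{nl}(s)$ of $M_4(\C)$ are affine in $s$. To a symbol $a$ we associate
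\begin{equation}
\label{def:al}
a_l:=-i\sum_{n=1}^3(\partial_{p_n}a)\,\Gamma_{nl}(0),\qquad l=1,\dots,6 .
\end{equation}

\begin{lemma}
\label{lem:loc}
Let $\lambda\ge1$ and $P\ge1$ satisfy $\hbar\lambda\le P$. Let $a\in\cS^j$ be supported in
$$
\Omega:=\{\lambda/2\le|k|\le2\lambda,\ |p|\le2P\}.
$$
There is $\kappa$, depending only on the exponents in \eqref{def:S}, such that under \eqref{boot}, with $C$ independent of $\lambda$ and $P$,
\begin{align}
\label{loc1}
\|a[R]\|_{L^\infty}+\|a[\cQ^\hbar_FR]\|_{L^\infty}&\le CP^\kappa\lambda^{-j},\\
\label{loc2}
\|a[R_\ini]\|_{L^2}&\le CP^\kappa\lambda^{-j-1},\\
\label{loc3}
\Big\|a[\cQ_F^\hbar R]-\sum_lF_l\,a_l[R]\Big\|_{L^2}&\le CP^\kappa\lambda^{-j-1}\,\|\nabla F\|_{L^2}.
\end{align}
\end{lemma}

\begin{proof}
We have
$$
a[S](x)=\iint\Xi(z,y)\,S(x-z,y)\,\dD z\,\dD y,\qquad\Xi(z,y):=\frac1{(2\pi)^6}\iint a(k,p)\,e^{ik\cdot z-ip\cdot y}\,\dD k\,\dD p .
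$$
On $\Omega$ we have $w\le5P$, so integrations by parts give, for some $\kappa'$,
\begin{equation}
\label{ker}
|\Xi(z,y)|\le CP^{\kappa'}\lambda^{3-j}\,\jb{\lambda z}^{-6}\,\jb y^{-6}.
\end{equation}
By \eqref{reg1} and \eqref{boot}, $|R|\le C$ and $|\cQ_F^\hbar R|\le C|y|$. This proves \eqref{loc1}.

By \eqref{ker} and the inequalities of Minkowski and Cauchy--Schwarz,
$$
\|a[S]\|_{L^2}\le CP^{\kappa'}\lambda^{-j}\|\jb y^{-3}S\|_{L^2}.
$$
We apply this bound to each term of $a[R_\ini]=\sum_n(-ik_n|k|^{-2}a)[\partial_{x_n}R_\ini]$, whose symbols belong to $\cS^{j+1}$. Then \eqref{H3} gives \eqref{loc2}.

By \eqref{ibp}, the function estimated in \eqref{loc3} is
$$
\sum_{n,l}\int_{-1/2}^{1/2}\iint\big(F_l(x-z+s\hbar y)-F_l(x)\big)\,y_n\,\Xi(z,y)\,\Gamma_{nl}(s)R(x-z,y)\,\dD z\,\dD y\,\dD s .
$$
Its $L^2$ norm is at most
$$
C\,\|R\|_{L^\infty}\|\nabla F\|_{L^2}\iint\big(|z|+\hbar|y|\big)\,|y|\,|\Xi(z,y)|\,\dD z\,\dD y .
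$$
We conclude with \eqref{ker} and $\hbar\le P/\lambda$.
\end{proof}

\subsection{Uniform smoothing of the field}
\label{sec:3.3}

Fix a radial $\chi\in C_c^\infty(\R^3)$, equal to $1$ on the unit ball and supported in the ball of radius $2$, and put $\varphi(k):=\chi(k)-\chi(2k)$. For dyadic $\lambda,\Lambda\ge1$ let $\Delta_\lambda:=\varphi(D/\lambda)$ and $\Delta_{\le\Lambda}:=\chi(D/\Lambda)$.

\begin{proposition}
\label{prop:smooth}
There is a universal integer $r$ with the following properties. The initial fields satisfy $\|F_\ini\|_*\le M_0$, where $M_0$ depends only on the constants in \eqref{H1} and \eqref{H3}. Under \eqref{boot} we have on $[0,T]$
\begin{align}
\label{sm1}
\|\partial_tF\|_{L^2}+\|\nabla F\|_{L^2}+\hbar\,\|\nabla^2F\|_{L^2}&\le C,\\
\label{sm2}
\|F-\Delta_{\le\Lambda}F\|_*&\le C\,\Lambda^{-1/8}.
\end{align}
\end{proposition}

\begin{proof}
The proof involves finitely many symbols, obtained from $\fj$ by cutoffs and by the operations $a\mapsto a^\sharp$ and $a\mapsto a_l$. Their exponents in \eqref{def:S} are universal; in particular they do not depend on $r$, $\lambda$ or $P$. Hence one universal integer $\kappa\ge1$ serves in all the estimates below. We take
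$$
r:=8\kappa+2 .
$$

\noindent\emph{Step 1: gain of one derivative.} By \eqref{RS} and \eqref{div},
$$
\cM\big(\Phi-\fj^\sharp[R]\big)=-\fj^\sharp[\cQ_F^\hbar R],\qquad\fj^\sharp\in\cS^1 .
$$
Let $\|u\|_\flat:=\|\,|k|\jb{\hbar k}\,\widehat u\|_{L^2}$. For $a=\fj^\sharp$ or $a=\partial_{p_n}\fj^\sharp$ we have $|k|\jb{\hbar k}|a|\le Cw^{\kappa+3}\jb p^{-2}$. Since $r\ge\kappa+3$, the Cauchy--Schwarz inequality in $p$ and \eqref{def:w} give
$$
\|a[S]\|_\flat\le C\,\cN_r(S).
$$
By \eqref{def:Q} and the Leibniz formula, $\cQ^\hbar_FR=\sum_ny_nS_n$ with $\cN_r(S_n)\le C\|F\|_*\,\cN_r(R)$. Using \eqref{ibp} and \eqref{reg3}, we obtain
$$
\|\fj^\sharp[R]\|_\flat+\|\fj^\sharp[\cQ_F^\hbar R]\|_\flat\le C .
$$
Also $\|\Phi(0)\|_\flat\le C$ by \eqref{H3}. Duhamel's formula gives $\|\Phi(t)\|_\flat\le C$, which is the bound on the space derivatives in \eqref{sm1}. The bound on $\partial_tF$ follows from Maxwell's equations, because $\|J\|_{L^2}\le C\|\Psi\|_{L^\infty}\|\Psi\|_{L^2}\le C$.

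\medskip
\noindent\emph{Step 2: a second division.} Let $P:=\lambda^{1/(4\kappa)}$ and assume that $\hbar\lambda\le P$. We claim that
\begin{equation}
\label{hold}
\|\Delta_\lambda F\|_{L^\infty}\le C\,\lambda^{-1/4}.
\end{equation}
Consider the symbols
$$
a:=\varphi(k/\lambda)\,\chi(p/P)\,\fj\in\cS^0,\qquad b:=a^\sharp\in\cS^1,\qquad c^{(l)}:=(b_l)^\sharp\in\cS^2,
$$
where $b_l$ is defined by \eqref{def:al}. They are supported in $\Omega$ and satisfy \eqref{def:S} uniformly in $\lambda$ and $P$. Set
$$
u_1:=b[R],\qquad u_2:=\sum_lF_l\,c^{(l)}[R].
$$
By \eqref{RS}, \eqref{div} and the Leibniz formula,
\begin{align*}
\cM\Delta_\lambda\Phi&=a[R]+e_0,\\
\cM u_1&=a[R]+\sum_lF_l\,b_l[R]+e_1,\\
\cM u_2&=\sum_lF_l\,b_l[R]+e_2,
\end{align*}
with the remainders
\begin{align*}
e_0&:=\big(\varphi(k/\lambda)(1-\chi(p/P))\,\fj\big)[R],\\
e_1&:=b[\cQ^\hbar_FR]-\sum_lF_l\,b_l[R],\\
e_2&:=\sum_l\Big(F_l\,c^{(l)}[\cQ_F^\hbar R]+(\partial_tF_l+\sigma\cdot\nabla F_l)\,c^{(l)}[R]\Big).
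\end{align*}
The Cauchy--Schwarz inequality in $p$ and \eqref{reg3} give $\|e_0\|_{L^2}\le CP^{2-r}=C\lambda^{-2}$. By \eqref{loc3} and \eqref{sm1}, $\|e_1\|_{L^2}\le CP^\kappa\lambda^{-2}$. In $e_2$ and $u_2$ we bound $F$ and its first derivatives in $L^2$ by \eqref{reg2} and \eqref{sm1}, and the averages in $L^\infty$ by \eqref{loc1}. This gives
$$
\|e_2\|_{L^2}+\|u_2\|_{L^2}\le CP^\kappa\lambda^{-2}.
$$
At $t=0$, \eqref{H3} and \eqref{loc2} give $\|\Delta_\lambda\Phi\|_{L^2}+\|u_1\|_{L^2}\le CP^\kappa\lambda^{-2}$. Since
$$
\cM(\Delta_\lambda\Phi-u_1+u_2)=e_0-e_1+e_2,
$$
Duhamel's formula yields $\|\Delta_\lambda\Phi-u_1\|_{L^2}\le CP^\kappa\lambda^{-2}$ on $[0,T]$. The spectrum of $\Delta_\lambda\Phi-u_1$ lies in $\{|k|\le2\lambda\}$. By Bernstein's inequality for this function and \eqref{loc1} for $u_1$,
$$
\|\Delta_\lambda\Phi\|_{L^\infty}\le CP^\kappa\lambda^{-1/2}+CP^\kappa\lambda^{-1}\le C\lambda^{-1/4},
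$$
which is \eqref{hold}.

\medskip
\noindent\emph{Step 3: summation.} We have $\|\Delta_\lambda F\|_*\le C(1+\hbar\lambda)^r\|\Delta_\lambda F\|_{L^\infty}$. If $\hbar\lambda\le\lambda^{1/(8r)}$, then $\hbar\lambda\le P$, and \eqref{hold} gives $\|\Delta_\lambda F\|_*\le C\lambda^{-1/8}$. If $\hbar\lambda>\lambda^{1/(8r)}$, then Bernstein's inequality and \eqref{reg2} with $m=14r$ give
$$
\|\Delta_\lambda F\|_*\le C\,\lambda^{3/2}(\hbar\lambda)^{-13r}\le C\lambda^{-1/8}.
$$
Summing over $\lambda>\Lambda$ proves \eqref{sm2}.

At $t=0$ the bound \eqref{hold} follows directly from \eqref{H3}, and \eqref{reg2} is \eqref{H1}. The same summation, together with $\|\Delta_{\le1}F_\ini\|_*\le C\|F_\ini\|_{L^2}$, gives $\|F_\ini\|_*\le M_0$ without using \eqref{boot}.
\end{proof}

\subsection{Proof of Theorem \ref{th:1}}
\label{sec:3.4}

\noindent\emph{Step 1: a uniform existence time.} For each integer $M\ge M_0+1$, let $T_M^\hbar$ be the supremum of the times $T$ such that the solution exists on $[0,T]$ and satisfies \eqref{boot}. Suppose that $T_M^\hbar$ is finite. Then $\Psi^\hbar$ is bounded on $[0,T_M^\hbar)$ by \eqref{reg1}, and so is $A^\hbar$ because $\partial_tA^\hbar=-E^\hbar$. The solution thus extends beyond $T_M^\hbar$, and by continuity
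\begin{equation}
\label{exit}
\|F^\hbar(T_M^\hbar)\|_*=M .
\end{equation}
By Bernstein's inequality and \eqref{sm1}, for $0\le s\le t\le T_M^\hbar$,
\begin{equation}
\label{low}
\|\Delta_{\le\Lambda}(F^\hbar(t)-F^\hbar(s))\|_*\le C\,\Lambda^{r+3/2}\,(t-s).
\end{equation}
Take the smallest $M$ allowed. If $T_M^\hbar\le1$, then \eqref{sm2}, \eqref{exit} and \eqref{low} give
$$
1\le\|F^\hbar(T_M^\hbar)-F^\hbar_\ini\|_*\le C\Lambda^{-1/8}+C\Lambda^{r+3/2}\,T_M^\hbar .
$$
Choosing $\Lambda$ large, we find $T_0>0$ such that $T_M^\hbar\ge T_0$ for all $\hbar$.

Now consider a sequence $\hbar\to0$. After a diagonal extraction, $T_M^\hbar\to T_M\in[T_0,\infty]$ for every $M$. The sequence $(T_M)$ is nondecreasing, and we define
\begin{equation}
\label{def:T}
T_*:=\lim_{M\to\infty}T_M .
\end{equation}
If $T<T_*$, then \eqref{boot} holds on $[0,T]$ for some $M$ and all small $\hbar$.

\medskip
\noindent\emph{Step 2: compactness.} Let $T<T_*$ and $\zeta_L(x):=1-\chi(x/L)$. Since $\|\jb xJ^\hbar\|_{L^2}\le C$ by Proposition \ref{prop:reg}, the energy estimate for Maxwell's equations gives
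$$
\|\zeta_LF^\hbar(t)\|_{L^2}\le\|\zeta_LF_\ini^\hbar\|_{L^2}+C/L .
$$
The right-hand side tends to zero as $L\to\infty$, uniformly in $\hbar$. With \eqref{sm1} and the theorems of Rellich and Ascoli, this shows that $(F^\hbar)$ is relatively compact in $C([0,T];L^2)$. By \eqref{sm2} and Bernstein's inequality, convergence in this space implies convergence in $C([0,T];L^\infty)$.

By \eqref{reg3}, $\jb p^2W^\hbar$ is bounded in $L^\infty(0,T;L^2)$. The equation $\cG R^\hbar=0$ reads
\begin{equation}
\label{wig}
\partial_tW^\hbar+\frac12\{\alpha_j,\partial_{x_j}W^\hbar\}-\cQ^\hbar_{F^\hbar}W^\hbar=-\frac i\hbar\,[h,W^\hbar].
\end{equation}
We test it against $\phi\,\Pi_\pm$, with $\phi\in C_c^\infty(\R^6)$. The right-hand side disappears because $\tr(\Pi_\pm[h,W^\hbar])=0$. In the variables $(x,y)$ the test function is in the Schwartz class, and $|\cQ^\hbar_{F^\hbar}R^\hbar|\le C|y||R^\hbar|$. Hence $\iint\phi f_\pm^\hbar$ is Lipschitz in time, uniformly in $\hbar$.

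After a further diagonal extraction, \eqref{conv} holds for every $T<T_*$, and $\jb p^2W^\hbar\rightharpoonup\jb p^2W$ weakly-$*$ in $L^\infty(0,T;L^2)$. We have $f_\pm=\tr(\Pi_\pm W)$, and $(f_\pm,F)$ has the regularity required of a weak solution.

\medskip
\noindent\emph{Step 3: the limit system.} For every Schwartz function $g(x,y)$, the product $y_jF^\hbar(t,x+s\hbar y)\,g$ converges to $y_jF(t,x)\,g$ in $L^2(\R^6)$, uniformly in $t\le T$ and $|s|\le\frac12$. Therefore $\cQ^\hbar_{F^\hbar}R^\hbar\to\cQ^0_FR$ as tempered distributions in $(x,y)$, and the left-hand side of \eqref{wig} converges to $\cV_FW$. Thus
\begin{equation}
\label{mult}
-\frac i\hbar\,[h,W^\hbar]\to\cV_FW\quad\text{in the sense of distributions.}
\end{equation}
It follows that $[h,W]=0$ and $\tr(\Pi_\pm\cV_FW)=0$. By Lemma \ref{lem:alg}, $f_\pm$ solve the Vlasov equations in \eqref{VM}. Since $\jb p^{-2}\in L^2(\R^3)$, the same lemma gives
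$$
\sn^\hbar=\int\tr W^\hbar\,\dD p\rightharpoonup\int(f_++f_-)\,\dD p,\qquad J^\hbar=\int\tr(\alpha W^\hbar)\,\dD p\rightharpoonup\int v\,(f_+-f_-)\,\dD p .
$$
We can thus pass to the limit in Maxwell's equations, and $(i)$ is proved.

\medskip
\noindent\emph{Step 4: the continuation criterion.} Suppose that $T_*<\infty$ and that $\|F(t)\|_{L^\infty}\le L$ on $[0,T_*)$. Let $C_0$ be the $L^1$ norm of the inverse Fourier transform of $\chi$, and fix an integer $M>\max(C_0L,M_0+1)$. Let $t<T_M$. For small $\hbar$ we have $t<T_M^\hbar\le T_*+1$, so \eqref{exit}, \eqref{sm2} and \eqref{low} give
$$
M\le C\Lambda^{-1/8}+C\Lambda^{r+3/2}\,(T_M^\hbar-t)+\|\Delta_{\le\Lambda}F^\hbar(t)\|_* .
$$
For fixed $\Lambda$, the terms of the last norm which contain derivatives are $O(\hbar)$. The remaining term is at most $C_0\|F^\hbar(t)\|_{L^\infty}$, which tends to $C_0\|F(t)\|_{L^\infty}$. We let successively $\hbar\to0$, $t\to T_M$ and $\Lambda\to\infty$, and obtain $M\le C_0L$. This contradiction proves $(ii)$. \qed

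\section{Analysis near a classical solution}
\label{sec:4}

\subsection{Proof of Theorem \ref{th:2}}
\label{sec:4.1}

Take any sequence $\hbar\to0$, and let $(f'_\pm,F')$ and $T_*$ be given by Theorem \ref{th:1}. This weak solution has the same initial value as $(f_\pm,F)$. We first show that the two solutions coincide on $[0,T']$ whenever $T'\le T$ and $T'<T_*$.

Put $\delta F:=F'-F$ and $g_\pm:=\jb p^2(f'_\pm-f_\pm)$. The vector fields $b_\pm:=(\pm v,\,E'\pm v\times B')$ on $\R^6$ are bounded and divergence free, and they belong to $L^\infty(0,T';H^1_{\rm loc})$. We have
$$
\partial_tg_\pm+b_\pm\cdot\nabla_{x,p}\,g_\pm=s_\pm,\qquad s_\pm:=\frac{2\,p\cdot E'}{\jb p^2}\,g_\pm-\jb p^2\,(\delta E\pm v\times\delta B)\cdot\nabla_pf_\pm .
$$
For such vector fields, every solution in $L^\infty(0,T';L^2)$ with a source in $L^1(0,T';L^2)$ is renormalized, by the commutator lemma of R.~DiPerna and P.-L.~Lions \cite[Lemma II.1]{DL}. It therefore satisfies the usual $L^2$ estimate. Since $\nabla_pf_\pm$ is bounded and compactly supported, we get
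$$
\|g_\pm(t)\|_{L^2}\le\int_0^t\|s_\pm\|_{L^2}\,\dD\tau\le C\int_0^t\big(\|g_\pm\|_{L^2}+\|\delta F\|_{L^2}\big)\,\dD\tau .
$$
Maxwell's equations and the Cauchy--Schwarz inequality in $p$ give
$$
\|\delta F(t)\|_{L^2}\le C\int_0^t\big(\|g_+\|_{L^2}+\|g_-\|_{L^2}\big)\,\dD\tau .
$$
By Gronwall's lemma, $g_\pm=0$ and $\delta F=0$.

If $T_*\le T$, then $F'=F$ is bounded on $[0,T_*)$, which contradicts Theorem \ref{th:1}~$(ii)$. Hence $T_*>T$. We deduce that there are $M$ and $\hbar_0$ such that
\begin{equation}
\label{unif}
T_M^\hbar>T\qquad\text{for all }\hbar\le\hbar_0 .
\end{equation}
Indeed, otherwise there would be a sequence $\hbar_j\to0$ with $T_j^{\hbar_j}\le T$, and \eqref{def:T} would give $T_*\le T$ along it. Finally, every sequence has a subsequence converging on $[0,T]$ to the same limit $(f_\pm,F)$, so the whole family converges. \qed

\subsection{Proof of Theorem \ref{th:3}}
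\label{sec:4.2}

The argument combines consistency and stability as in \cite[Section 3.2]{FG2}, with a corrector for the stiff term. By \eqref{unif}, the estimates of Section \ref{sec:3} hold on $[0,T]$ for $\hbar\le\hbar_0$.

\medskip
\noindent\emph{Step 1: the limit and its corrector.} The Foldy--Wouthuysen matrix
$$
U(p):=\frac{\jb p+h(p)\beta}{\sqrt{2\jb p(\jb p+1)}}
$$
is smooth and unitary, and $hU=\jb p\,U\beta$. Hence $[h,W]=0$ if and only if $W=U\,\mathrm{diag}(Z_+,Z_-)\,U^*$ with $Z_\pm\in M_2(\C)$. Since $\Pi_\pm\alpha\Pi_\pm=\pm v\Pi_\pm$, problem \eqref{spin} takes the form
$$
\big(\partial_t\pm v\cdot\nabla_x+(E\pm v\times B)\cdot\nabla_p\big)Z_\pm=\ell_\pm(Z_+,Z_-).
$$
The terms $\ell_\pm$ come from the derivatives of $U$. They are linear, of order zero, and have smooth bounded coefficients. This system has bounded propagation speeds, so it has a unique smooth compactly supported solution. By Lemma \ref{lem:alg}, $\tr(\Pi_\pm W)$ solves the same linear transport problem as $f_\pm$. Thus $\tr(\Pi_\pm W)=f_\pm$, and the current in \eqref{VM} is $J=\tr(\alpha R(\cdot,0))$.

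By \eqref{spin}, $\cV_FW$ anticommutes with $h$. The smooth compactly supported matrix
$$
W_1:=\frac i{2\jb p^2}\,h\,\cV_FW
$$
therefore satisfies $i[h,W_1]=-\cV_FW$, so that
\begin{equation}
\label{corr}
\Big(\cV_F+\frac i\hbar[h,\cdot]\Big)(W+\hbar W_1)=\hbar\,\cV_FW_1 .
\end{equation}
Let $R_1$ correspond to $W_1$, and set
$$
R_{\rm app}:=R+\hbar R_1,\qquad\delta R:=R^\hbar-R_{\rm app},\qquad\delta F:=F^\hbar-F .
$$
The functions $R_{\rm app}(t)$ are bounded in the Schwartz class, uniformly in $t$ and $\hbar$.

\medskip
\noindent\emph{Step 2: consistency.} Let $\cG$ be built with the quantum field $F^\hbar$. By \eqref{corr},
\begin{equation}
\label{res}
\cG\,\delta R=-\hbar\,\cV_FR_1+(\cQ_F^\hbar-\cQ_F^0)R_{\rm app}+\cQ^\hbar_{\delta F}R_{\rm app}.
\end{equation}
By \eqref{def:P} and \eqref{boot}, for every function $S$,
\begin{equation}
\label{flat}
\cE_t(S)\le C\sum_{|\gamma|+|\gamma'|\le2}\|\jb y^2(\hbar\partial_x)^\gamma\partial_y^{\gamma'}S\|_{L^2}.
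\end{equation}
The difference $F(x+s\hbar y)-F(x)$ is $O(\hbar\jb y)$ with all its derivatives. Hence the first two terms in \eqref{res} are $O(\hbar)$ in the norm $\cE_t$. In the third term we integrate first in $x$, bounding the translates of $\delta F$ in $L^2_x$ and $R_{\rm app}$ in $L^\infty_x$. This gives
$$
\cE_t\big(\cQ^\hbar_{\delta F}R_{\rm app}\big)\le C\sum_{n=0}^2\|(\hbar\nabla)^n\delta F\|_{L^2}\le C\|\delta F\|_{L^2}+C\hbar,
$$
where the smoothing estimate \eqref{sm1} has absorbed the loss of two derivatives. Therefore
\begin{equation}
\label{cons}
\cE_t(\cG\,\delta R)\le C\,\|\delta F\|_{L^2}+C\hbar .
\end{equation}

\medskip
\noindent\emph{Step 3: stability.} We apply \eqref{stab} to $(\cP^+)^m\delta R$ for $m\le2$. By \eqref{comm}, the commutators involve only $F^\hbar$ and $\hbar\nabla F^\hbar$, which are bounded. With \eqref{cons} we obtain
\begin{equation}
\label{fin1}
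\cE_t(\delta R(t))\le\cE_0(\delta R(0))+C\int_0^t\big(\cE_\tau(\delta R(\tau))+\|\delta F(\tau)\|_{L^2}+\hbar\big)\,\dD\tau .
\end{equation}
Let $\delta\rho(X,Y)$ be the kernel associated with $\delta R$ by \eqref{def:R}, with the potential $A^\hbar$. We apply \eqref{sob} to $X\mapsto\delta\rho(X,Y)$, evaluate at $X=Y$, square, and integrate in $Y$. By Proposition \ref{prop:weyl} the powers of $\hbar$ cancel, and
$$
\|\delta R(t,\cdot,0)\|_{L^2(\R^3)}\le C\,\cE_t(\delta R(t)).
$$
Hence $\|J^\hbar-J\|_{L^2}\le C\cE_t(\delta R)+C\hbar$, and Maxwell's equations give
\begin{equation}
\label{fin2}
\|\delta F(t)\|_{L^2}\le\|\delta F(0)\|_{L^2}+C\int_0^t\big(\cE_\tau(\delta R(\tau))+\hbar\big)\,\dD\tau .
\end{equation}
We add \eqref{fin1} and \eqref{fin2} and apply Gronwall's lemma. Since $\cE_t(\hbar R_1)\le C\hbar$ by \eqref{flat}, the theorem follows. \qed

\section{Examples and optimality}
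\label{sec:5}

We first check, with the usual superposition of coherent states, that every smooth classical datum is the limit of an admissible family.

\begin{proposition}
\label{prop:data}
Let $W_\ini\in C_c^\infty(\R^6;M_4(\C))$ be Hermitian, and put $R_\ini:=\int W_\ini e^{iy\cdot p}\dD p$. Let $F_\ini\in\bigcap_mH^m$ satisfy $\Div B_\ini=0$ and $\Div E_\ini=\int\tr W_\ini\,\dD p$. Then there is an admissible family such that
$$
\cE_0(R_\ini^\hbar-R_\ini)+\|F_\ini^\hbar-F_\ini\|_{L^2}\le C\hbar .
$$
If $W_\ini\ge0$ and $\iint\tr W_\ini=1$, then $\hat\rho^\hbar_\ini$ is a density operator.
\end{proposition}

\begin{proof}
The potential $A:=\curl(-\Delta_x)^{-1}B_\ini$ is bounded with all its derivatives, because $\jb k^m\widehat A\in L^1$ for all $m$. Take $A^\hbar_\ini:=A$ and $F_\ini^\hbar:=(e^{\hbar\Delta_x/4}E_\ini,B_\ini)$. With $Z(z,q):=W_\ini(z,q-A(z))$, define
$$
\rho_\ini^\hbar(X,Y):=\iint Z(z,q)\,\phi_{z,q}(X)\,\overline{\phi_{z,q}(Y)}\,\dD z\,\dD q,\qquad\phi_{z,q}(X):=\frac{e^{-|X-z|^2/(2\hbar)}\,e^{iq\cdot X/\hbar}}{(\pi\hbar)^{3/4}}.
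$$
A Gaussian computation gives
$$
R_\ini^\hbar=\exp\Big(-\frac{\hbar|y|^2}4-iy\cdot\int_{-1/2}^{1/2}A(x+s\hbar y)\,\dD s\Big)\;e^{\hbar\Delta_x/4}\big(e^{iy\cdot A(x)}R_\ini\big).
$$
Taking $y=0$ shows that the constraint on $\Div E^\hbar_\ini$ holds. Moreover $R^\hbar_\ini-R_\ini=O(\hbar)$ in every Schwartz seminorm. This gives \eqref{H3} and, by \eqref{flat}, the stated estimate.

The positive and negative parts of $Z$ define two nonnegative operators, and their spectral decompositions provide a representation \eqref{orb}. For $G=\jb x^m$ or $G=\bp_{j_1}\cdots\bp_{j_m}$, and $u\in L^2$, we then have
$$
\|G\Psi^\hbar_\ini\|_{L^2}^2\le C\iint_{\mathrm{supp}\,Z}\|G\phi_{z,q}\|_{L^2}^2\,\dD z\,\dD q,\qquad\|(G\Psi_\ini^\hbar)^*u\|_{\ell^2}^2\le C\iint_{\mathrm{supp}\,Z}\Big|\int u\,\overline{G\phi_{z,q}}\,\dD X\Big|^2\dD z\,\dD q .
$$
The first inequality gives \eqref{H1}. Each component of $\bp^m\phi_{z,q}$ is a finite sum of terms $q^\gamma c(X,z)e^{iq\cdot X/\hbar}$ with $\sup_X\int|c(X,z)|^2\dD z\le C$. By Plancherel's theorem in $q$, the second integral is at most $C\hbar^3\|u\|_{L^2}^2$, which is \eqref{H2}.
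\end{proof}

Slater determinants can also be admissible. Let $\zeta\in C_c^\infty(\R^3;\R)$ satisfy $\sum_{l\in\Z^3}\zeta(x+l)^2=1$, and let $e\in\C^4$ be a unit vector. Let $q_1,\dots,q_N$ be the points of $2\pi\hbar\Z^3$ in the unit ball, so that $N\simeq\hbar^{-3}$. Take
$$
\psi_j=N^{-1/2}\,\zeta(x)\,e^{iq_j\cdot x/\hbar}\,e,\qquad A_\ini=0,\qquad E_\ini=\nabla\Delta_x^{-1}\zeta^2 .
$$
Then $N\hat\rho^\hbar_\ini$ is an orthogonal projection of rank $N$. Condition \eqref{H1} is immediate, and \eqref{H2} follows from Parseval's identity for Fourier series. Condition \eqref{H3} holds because $R^\hbar_\ini=\zeta(X)\zeta(Y)N^{-1}\sum_je^{iq_j\cdot y}\,ee^*$. The limit of $W_\ini^\hbar$ is discontinuous in $p$ and does not commute with $h$, and Theorem \ref{th:1} applies.

We finally show that the order $\hbar$ in Theorem \ref{th:3} is optimal. Suppose that $\sup_t\|W^\hbar-W\|_{L^2}=o(\hbar)$ along a sequence. Since $[h,W]=0$, \eqref{mult} forces $\cV_FW=0$. Take $B(0)=0$ and $W_\ini=\frac12f\,\Pi_+$, with $0\ne f\in C_c^\infty(\R^6)$. The off-diagonal part of $\alpha_j$ is $2\jb p\,\partial_{p_j}\Pi_+$, so at $t=0$
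$$
\cV_FW=\frac12\big(\jb p\,\partial_{x_j}f+E_jf\big)\,\partial_{p_j}\Pi_+ .
$$
The three matrices $\partial_{p_j}\Pi_+$ are linearly independent, so $\jb p\nabla_xf+Ef=0$. Along each line in $x$ this is a linear differential equation, and $f$ has compact support. Hence $f=0$, a contradiction.

\section{Conclusion}
\label{sec:6}

We have derived the relativistic Vlasov--Maxwell system from the Dirac--Maxwell system in three dimensions, for large mixed-state data and without regularizing the coupling. Weyl's variables enter in two ways. They give a stability estimate that is uniform in $\hbar$, as in \cite{FG2}. They also make the force a multiplication, so that the field can be taken out of the momentum averages and the division lemma can be applied a second time.

Our results do not describe what happens after a possible blow-up of the limiting field. They do not cover a single orbital carrying a charge of order one, which is excluded by \eqref{H2}. Finally, the model \eqref{DM} contains neither exchange terms nor the polarization of the Dirac sea.

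\appendix
\section{Proof of Proposition \ref{prop:reg}}
\label{appA}

Let $u$ solve $i\hbar\partial_tu=Hu$. By \eqref{comm} and $[\bp_j,K]=-i\hbar\partial_jK$,
\begin{equation}
\label{A1}
\Big|\Big(\partial_t+\frac i\hbar H\Big)\bp^nu\Big|\le C_n\sum_{j+l=n-1}|(\hbar\nabla)^jF|\,|\bp^lu| .
\end{equation}
Since $H$ is self-adjoint, $\frac{\dD}{\dD t}\|\bp^nu\|_{L^2}$ is bounded by the $L^2$ norm of the right-hand side.

\medskip
\noindent\emph{Proof of \eqref{reg1}.} Take $u=\Psi c$ with $c\in\ell^2$, and $n\le2$. By \eqref{A1}, \eqref{boot}, \eqref{H2} and Gronwall's lemma,
\begin{equation}
\label{A2}
\sum_{n=0}^2\|\bp^n\Psi(t)c\|_{L^2}\le C\,\hbar^{3/2}\,\|c\|_{\ell^2}.
\end{equation}
By \eqref{sob}, $|\Psi(t,x)c|\le C\|c\|_{\ell^2}$ for all $x$ and $c$. The map $\Psi(t,x):\ell^2\to\C^4$ has rank at most $4$, so its Hilbert--Schmidt norm $|\Psi(t,x)|$ is at most $2C$. Since $|R(x,y)|\le|\Psi(X)|\,|\Psi(Y)|$, this proves \eqref{reg1}.

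\medskip
\noindent\emph{Proof of \eqref{reg2}.} Set
$$
\mathcal U_m:=\sum_{n=0}^m\big(\|\bp^n\Psi\|_{L^2}+\|(\hbar\nabla)^nF\|_{L^2}\big).
$$
The potential $A$ cancels when a sesquilinear expression in $\Psi$ is differentiated, so
$$
|(\hbar\nabla)^nJ|\le C_n\sum_{j+l=n}|\bp^j\Psi|\,|\bp^l\Psi| .
$$
Let $j+l=n\le m$. We use H\"older's inequality with exponents $2n/j$ and $2n/l$, and then \eqref{GN}, which also applies to $F$ by taking $A=0$. This gives
$$
\big\||(\hbar\nabla)^jF|\,|\bp^l\Psi|\big\|_{L^2}+\big\||\bp^j\Psi|\,|\bp^l\Psi|\big\|_{L^2}\le C_m\big(\|F\|_{L^\infty}+\|\Psi\|_{L^\infty}\big)\,\mathcal U_m,
$$
the case $n=0$ being obvious. By \eqref{A1} with $u=\Psi$, the energy estimate for Maxwell's equations, \eqref{boot} and \eqref{reg1}, we get $\frac{\dD}{\dD t}\mathcal U_m\le C_m\,\mathcal U_m$. Hence $\mathcal U_m\le C_m$.

For the moments in $x$, we use the conservation law $\partial_t|\Psi|^2+\Div\sum_j\psi_j^*\alpha\psi_j=0$. We test it against the bounded weights $\jb x^{2m}(1+\epsilon\jb x)^{-2m}$, whose logarithmic gradients are bounded by $2m$. Letting $\epsilon\to0$ gives $\|\jb x^m\Psi(t)\|_{L^2}\le e^{mt}\|\jb x^m\Psi_\ini\|_{L^2}$, which completes the proof of \eqref{reg2}. An integration by parts then bounds the mixed moments:
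\begin{equation}
\label{A3}
\|\jb x^m\bp^n\Psi\|_{L^2}^2\le C_{m,n}\,\|\jb x^{2m}\Psi\|_{L^2}\;\mathcal U_{2n}\le C_{m,n}.
\end{equation}

\medskip
\noindent\emph{Proof of \eqref{reg3}.} By \eqref{def:P},
$$
2D_y=\cP^++\cP^--\hbar y\times(B^+-B^-),\qquad\hbar D_x=\cP^+-\cP^--\hbar y\times(B^++B^-).
$$
By \eqref{boot}, the coefficients $\hbar y\times B^\pm$, and their derivatives of order at most $r$ in $\hbar\partial_x$ and $\partial_y$, are bounded by $C\jb{\hbar y}$. The components of $\cP^+$ commute with those of $\cP^-$, since they represent left and right multiplications. By induction, for $|\gamma|+|\gamma'|\le r$,
$$
|(\hbar\partial_x)^\gamma\partial_y^{\gamma'}R|\le C\,\jb{\hbar y}^r\sum_{j+l\le r}|(\cP^+)^j(\cP^-)^lR| .
$$
We have $\jb{\hbar y}\le\sqrt2\,\jb X\jb Y$. Also $\hat\rho=\Psi\varepsilon\Psi^*$, where $\varepsilon=\mathrm{diag}(\varepsilon_j)$ is unitary. Proposition \ref{prop:weyl} and H\"older's inequality for the Schatten norms $\|\cdot\|_{\mathfrak S^q}$ give
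$$
\cN_r(R)\le C\hbar^{-3/2}\sum_{G,G'}\|(G\Psi)\,\varepsilon\,(G'\Psi)^*\|_\HS\le C\hbar^{-3/2}\sum_G\|G\Psi\|_{\mathfrak S^4}^2,
$$
where $G$ and $G'$ run over the operators $\jb x^r\bp_{j_1}\cdots\bp_{j_n}$ with $n\le r$. Finally, by \eqref{A2} and \eqref{A3},
$$
\|G\Psi\|_{\mathfrak S^4}^2=\|\Psi^*G^*G\Psi\|_\HS\le\|\Psi\|_\op\,\|G^*G\Psi\|_{L^2}\le C\hbar^{3/2}.
$$
This proves \eqref{reg3}. \qed

\end{document}
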